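\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\eps}{\epsilon}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\dH}{d_{\mathrm{H}}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}

\title{Learning Mixtures of Non-Spherical Gaussians\\ in Quasi-Polynomial Time}
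\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study density estimation for mixtures of $k$ Gaussians on $\R^d$ with unknown, non-spherical covariances. In high dimensions, known algorithms take time exponential in $k$, even if every covariance is within a factor of two of the identity. We develop an algorithm that approximately locates every well-conditioned Gaussian contained in an arbitrary distribution. It alternates between a convex likelihood fit and a step that reads a mean and a full covariance matrix off the score of the fitted density. We obtain the following results, with no separation assumption and no bound on the means.
\begin{itemize}[leftmargin=*]
\item {\bf Well-Conditioned Mixtures} If every covariance has condition number at most $\kappa$, where $\kappa\ge2$, we learn the mixture to total variation error $\eps$ in time $d^{O(m^*)}$, for
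\[ m^*=\kappa\left(\frac{\log k}{\log \kappa}+\log\frac1\eps\right). \]
For constant $\kappa$ this is $d^{O(\log(k/\eps))}$. The best previous bound was $d^{\poly(k/\eps)}$, under additional assumptions. Our algorithm is also agnostic in Hellinger distance.
\item {\bf A Matching Lower Bound} Statistical Query algorithms for this task have complexity $d^{\Omega(m^*)}$ in high dimensions, provided that $k\geq\kappa\log(1/\eps)$ and that $\kappa$ and $1/\eps$ exceed an absolute constant.
\item {\bf Unknown Common Covariance} If the weights are at least inverse-polynomial, we learn mixtures with an arbitrary unknown common covariance in quasi-polynomial time. The same holds if the covariances are only within a constant factor of one another. Without the condition on the weights, this class contains the ``parallel pancakes'' instances behind the known $d^{\Omega(k)}$ lower bound.
\end{itemize}
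\end{abstract}

\newpage

\section{Introduction}\label{sec:intro}

A $k$-mixture of Gaussians ($k$-GMM) is a distribution $F=\sum_{i=1}^k w_iN(\mu_i,\Sigma_i)$ on $\R^d$. Learning such a distribution from samples is a central problem in the theory of latent variable models. Its statistical side is understood: $\widetilde\Theta(kd^2/\eps^2)$ samples are necessary and sufficient for total variation error $\eps$~\cite{ABH18}. Polynomial-time algorithms are known for every fixed $k$~\cite{MV10,BS10,BDJ22}. We are interested in the running time when $k$ grows along with $d$.

Two extreme cases are understood. When all covariances equal the identity, quasi-polynomial algorithms~\cite{DK20,GKL24} were followed by polynomial ones, for separated means~\cite{LL22}, for bounded means through the implicit moment method of Diakonikolas and Kane~\cite{DK24}, and recently for arbitrary means~\cite{DD26}. When the covariances are unrestricted, Statistical Query (SQ) algorithms have complexity $d^{\Omega(k)}$~\cite{DKS17}, and there is cryptographic evidence of hardness~\cite{BRST21,GVV22}.

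Much less is known between these extremes. To our knowledge, no algorithm with running time subexponential in $k$ and $d$ was known even when $I\preceq\Sigma_i\preceq2I$ for all $i$. Yet the hard instances of~\cite{DKS17}, known as parallel pancakes, are quite special. Their components share a covariance that is very thin in one direction, and some of their weights are exponentially small in $k$. {\em We show that if either feature is absent, the mixture can be learned in quasi-polynomial time.}

\subsection{Efficiently Learning Non-Spherical Mixtures}\label{ssec:results}

\paragraph{Well-Conditioned Mixtures}
We call a mixture {\em $\kappa$-conditioned} if $\lambda_{\max}(\Sigma_i)\leq\kappa\lambda_{\min}(\Sigma_i)$ for every $i$. The means and weights are arbitrary, and different components may have unrelated eigenvectors and unrelated scales. Throughout, $d,\kappa\geq2$, $\eps\le1/2$, and
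\begin{equation}\label{eq:mstar}
m^*:=\kappa\left(\frac{\log k}{\log\kappa}+\log\frac1\eps\right).
\end{equation}

The best previous algorithm is due to Chen, Kontonis and Shah~\cite{CKS24}. It runs in time $d^{\poly(k\kappa\log(R)/\eps)}$, assuming that all covariances have a common scale, that the parameters lie in a ball of radius $R$, and that the weights are at least $1/\poly(k)$. They ask whether the dependence on $\eps$ can be improved. The discussion in~\cite{GKL24} describes the exponential running time as unavoidable in view of~\cite{DKS17}. We improve the dependence on both $k$ and $1/\eps$ exponentially and remove the side conditions (see Theorem~\ref{thm:cond}).

\begin{theorem}[Density Estimation for Well-Conditioned GMMs]\label{thm:cond-inf}
There is an algorithm that, given $k,\kappa,\eps$ and samples from a $\kappa$-conditioned $k$-GMM $F$ on $\R^d$, uses $d^{O(m^*)}$ samples and time, and with high probability outputs a density $h$ with $\dtv(h,F)\leq\eps$.
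\end{theorem}

The hypothesis is not itself a GMM, but it has a closed form and can be evaluated and sampled. If the data come from a distribution at Hellinger distance $\mathrm{OPT}$ from the class, the error is $O(\mathrm{OPT})+\eps$.

Several familiar models are special cases. A mixture with $\Sigma_i\preceq I$, observed with additive noise $N(0,\sigma^2I)$, has $\kappa\le1+\sigma^{-2}$. A mixture of linear regressions with bounded regressors and noise levels in $[\sigma,1]$ has $\kappa=O(\sigma^{-2})$, even if each component has its own intercept and its own covariate distribution $N(a_i,B_i)$ with $I\preceq B_i\preceq 2I$. Windows of any length from a mixture of stationary Gaussian time series are $\kappa$-conditioned if each spectral density varies by a factor of at most $\kappa$.

\paragraph{A Matching Lower Bound}
The exponent in Theorem~\ref{thm:cond-inf} matches an SQ lower bound in all three parameters, including the factor $1/\log\kappa$ (see Theorem~\ref{thm:sq}).

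\begin{theorem}[SQ Lower Bound]\label{thm:sq-inf}
Suppose that $\kappa$ and $1/\eps$ exceed an absolute constant, that $k\geq\kappa\log(1/\eps)$, and that $d\ge\poly(m^*)$. Any SQ algorithm that learns $\kappa$-conditioned $k$-GMMs to total variation error $\eps$ makes either $2^{d^{\Omega(1)}}$ queries or a query of tolerance $d^{-\Omega(m^*)}$.
\end{theorem}

\paragraph{Mixtures with an Unknown Common Covariance}
The condition number depends on the choice of coordinates. The affine-invariant assumption is that the covariances are comparable {\em to each other}. This alone does not help, because the parallel pancakes have equal covariances. Buhai and Steurer~\cite{BS23} showed that a lower bound on the weights changes the picture. For separated mixtures with a common covariance, they gave a quasi-polynomial test, and a quasi-polynomial clustering algorithm when the means are collinear. We learn the distribution for arbitrary means and without separation (see Theorem~\ref{thm:aff}).

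\begin{theorem}[Density Estimation for GMMs with Comparable Covariances]\label{thm:aff-inf}
Let $F$ be a GMM on $\R^d$ with all weights at least $w$. Suppose that $\Sigma_0\preceq\Sigma_i\preceq\kappa\Sigma_0$ for all $i$, where $\Sigma_0$ is unknown and has eigenvalues in $[2^{-b},2^b]$. Then $F$ can be learned to total variation error $\eps$ with $d^{\poly(\kappa)\log^3(db/(w\eps))}$ samples and time.
\end{theorem}

Here $b$ plays the role of a bit complexity, so $\Sigma_0$ may be exponentially ill-conditioned. Quasi-polynomial complexity is necessary for SQ algorithms already for uniform weights and equal covariances~\cite{DKKLP25}. We do not claim that the exponent in Theorem~\ref{thm:aff-inf} is optimal.

\subsection{Main Result: Locating the Gaussians in a Distribution}\label{ssec:intro-main}

Both algorithms rest on a list-decoding result for the mean and the covariance together. We measure how far $p=N(\mu,\Sigma)$ is from a {\em reference} $c=N(\nu,S)$ by the {\em energy}
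\[
\cE(p,c)=\|S^{-1/2}(\Sigma-S)\Sigma^{-1/2}\|_F^2+\|S^{-1/2}(\mu-\nu)\|_2^2 .
\]
The formal version of the following statement is Proposition~\ref{prop:main}.

\begin{proposition}[Finding References, Informal]\label{prop:inf}
Let $P=\alpha p+(1-\alpha)P'$, where $p=N(\mu,\Sigma)$ with $I\preceq\Sigma\preceq\kappa I$ and $P'$ is arbitrary. Let $E=\kappa\log(2/\alpha)/\log\kappa$. Given samples from $P$, one can compute in time $d^{O(E+\kappa)}$ a list of $O(\alpha^{-2}\log d)$ Gaussians that with high probability contains some $c$ with $\cE(p,c)=O(E)$.
\end{proposition}

\paragraph{Discussion}
For constant $\kappa$, the proposition recovers the mean in Euclidean norm and the covariance in Frobenius norm to error $O(\sqrt{\log(2/\alpha)})$. Such a reference can still be far from $p$ in total variation distance. It is close enough, however, that $p$ is well approximated by $c$ times the square of a polynomial of logarithmic degree. This turns density estimation into a convex problem.

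\paragraph{Comparison to Prior Work}
The density estimator of~\cite{DK24} expands the mixture around one standard Gaussian and uses the fact that the resulting moment tensors have rank at most $k$. With unequal covariances these tensors need not have low rank, and the expansion need not converge. We use many expansions, each around its own reference, and we expand square roots of densities.

The closest idea to ours is due to Gatmiry, Kelner and Lee~\cite{GKL24}. For identity covariances, they alternate between fitting the score by local polynomials and using it to denoise samples into warm starts for the means. We keep this alternation and change both of its steps. We show that the score near a single sample also gives a warm start for the whole covariance. We fit by maximum likelihood, which gives a guarantee for each component regardless of the rest of the distribution.

\subsection{Technical Overview}\label{ssec:overview}

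\subsubsection{Proof Overview of Proposition~\ref{prop:inf}}

\paragraph{From References to a Density}
Suppose that a given list contains a reference $c$ with $\cE(p,c)\le E$. A calculation with Mehler's formula shows that $p$ is close to $f^2c$ for a polynomial $f$ of degree $O(E+\kappa)$. We maximize the likelihood over the convex hull of all such densities. The maximizer $h$ may be a poor model of $P$. However, its first-order optimality condition forces $h\geq\Omega(\alpha)p$ on a constant fraction of the mass of $p$.

\paragraph{From a Density to References}
There is therefore a distribution $r$ within relative entropy $O(\log(2/\alpha))$ of both $h$ and $p$. Add Gaussian noise of variance $t$ to all three. By de Bruijn's identity, the scores of the smoothed $h$ and the smoothed $p$ are close at $x+\sqrt t\,G$, on average over $x\sim r$, $G\sim N(0,I)$ and $t$. The error does not depend on the dimension.

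A sample $x\sim P$ comes from $r$ with probability $\Omega(\alpha)$. Once this has happened, we can redraw the noise $G$ as often as we like. The score of the smoothed $p$ is affine with linear part $-(\Sigma+tI)^{-1}$, so regressing the score of the smoothed $h$ on $G$ estimates $\Sigma$. A second sample gives the mean.

\paragraph{Closing the Loop}
The quality of the new reference depends only on $\alpha$ and $\kappa$, and not on the quality of the old one. We therefore reveal the coordinates one at a time. Each new coordinate adds $O(\kappa)$ to the energy, and the two steps above remove the increase.

\subsubsection{From Proposition~\ref{prop:inf} to Learning Mixtures}

\paragraph{Well-Conditioned Mixtures}
We find a reference for every component of non-negligible weight and maximize the likelihood once more, with a higher degree. The same optimality condition now gives the Hellinger guarantee.

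\paragraph{Comparable Covariances}
We look for coordinates in which the mixture is well-conditioned. We start by adding so much noise that the original coordinates work. We then halve the noise repeatedly, each time learning the density and using it to update the coordinates. The update uses the Hessians of the negative log-density. Each Hessian is an average of the inverse covariances minus a positive semidefinite term of small trace. Since no weight is tiny, the mixture has an edge in every direction, and near that edge the Hessian shows the true curvature in that direction. We prove that a common upper bound of these Hessians with locally minimal determinant approximates the inverse covariances up to polylogarithmic factors.

\subsection{Prior and Related Work}\label{ssec:related}

\paragraph{Non-Spherical Mixtures}
Anderson et al.~\cite{ABBKS24} cluster separated mixtures with a common covariance and arbitrary means from $d^{O(\log(1/w))}f(1/w)$ samples, for some function $f$. Their aim is a small exponent of $d$, whereas Theorem~\ref{thm:aff-inf} is quasi-polynomial in all parameters jointly. List-decodable covariance estimation was studied in~\cite{IK22,DKLPP23}. These works need no bound on the condition number and achieve relative Frobenius error $\poly(1/\alpha)$. For the mean of a spherical Gaussian, quasi-polynomial list-decoding goes back to~\cite{DKS18,KSS18}.

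\paragraph{Lower Bounds}
Our lower bound uses the method of~\cite{FGRVX17,DKS17}, with a hidden subspace as in~\cite{DKPZ23}, where quasi-polynomial lower bounds were shown for mixtures with bounded covariances. The new part is an instance that matches $\Omega(m^*)$ moments.

\paragraph{Tools}
Squared polynomials times a Gaussian were used as densities by Gallant and Nychka~\cite{GN87}. The optimality condition for mixture likelihoods and the greedy method for reaching it are classical~\cite{Lin83,LB99}. The robustness of maximum likelihood over convex classes is known from the theory of $\rho$-estimators~\cite{BB18}. Our loop over coordinates resembles the ground state algorithm of Landau, Vazirani and Vidick~\cite{LVV15}. We minimize determinants by the iteration of~\cite{FHB03}. We prove the versions of these tools that we need.

\subsection{Organization}

Section~\ref{sec:prelims} fixes notation and records two facts. Section~\ref{sec:main} proves Proposition~\ref{prop:inf}. Section~\ref{sec:apps} contains the two learning algorithms and the lower bound.

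\section{Preliminaries}\label{sec:prelims}

\paragraph{Notation}
All data distributions have densities, and we identify a distribution with its density. Logarithms are natural. For matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_F$ the Frobenius norm. Functions act on symmetric matrices through their eigenvalues. We write $\gamma$ for the standard Gaussian density in any dimension and $G$ for a standard Gaussian vector. For a density $q$ and $t>0$, we let $q_t=q*N(0,tI)$. The {\em score} of $q_t$ is $\nabla\log q_t$.

The Hellinger distance is $\dH(p,q)=\|\sqrt p-\sqrt q\|_{L^2}$. It satisfies $\dtv\leq\dH\leq\sqrt2$, and $\dH^2$ is jointly convex. We will use the inequality
\begin{equation}\label{eq:elem}
(1-x)^{-1/2}\leq e^x\qquad(0\leq x\leq3/4).
\end{equation}
Running times count operations on real numbers. We treat elementary functions, eigendecompositions, and sampling from uniform and Gaussian distributions as exact.

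\paragraph{Hermite Analysis and Scores}
Let $\phi_0,\phi_1,\ldots$ be the Hermite polynomials, normalized to be orthonormal under $N(0,1)$. Their products, after an affine change of variables, give an orthonormal polynomial basis $\{\phi_{c,a}\}_a$ of $L^2(c)$ for any Gaussian $c$.

\begin{fact}[Mehler's Formula]\label{fact:mehler}
For $x,y\in\R$ and $-1<z<1$,
\[
\sum_{j\geq0}z^j\phi_j(x)\phi_j(y)\sqrt{\gamma(x)\gamma(y)}
=\frac{1}{\sqrt{2\pi(1-z^2)}}\exp\left(-\frac{1-z}{1+z}\,\frac{(x+y)^2}{8}-\frac{1+z}{1-z}\,\frac{(x-y)^2}{8}\right).
\]
\end{fact}

\begin{fact}[Relative de Bruijn Identity; see~\cite{Ver10}]\label{fact:db}
For densities $r,q$ on $\R^n$ with finite second moments,
\[
\int_0^\infty\E_{y\sim r_t}\|\nabla\log r_t(y)-\nabla\log q_t(y)\|_2^2\,dt\leq2\,\KL(r\|q).
\]
\end{fact}

\noindent Indeed, the integrand equals $-2\frac{d}{dt}\KL(r_t\|q_t)$, and $0\le\KL(r_t\|q_t)\leq\KL(r\|q)$.

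\section{Main Result: Proof of Proposition~\ref{prop:inf}}\label{sec:main}

Section~\ref{ssec:formal} states the result. Sections~\ref{ssec:fit} and~\ref{ssec:extract} develop the two steps of the algorithm, and Section~\ref{ssec:alg} combines them.

\subsection{Formal Framework and Statement of Main Result}\label{ssec:formal}

Let $\cG_n$ be the set of Gaussians $N(\mu,\Sigma)$ on $\R^n$ with $I\preceq\Sigma\preceq\kappa I$.

\begin{definition}[Energy]\label{def:energy}
For $p=N(\mu,\Sigma)$ and $c=N(\nu,S)$ on $\R^n$, let $\cE(p,c)=J(\Sigma,S)+\|S^{-1/2}(\mu-\nu)\|_2^2$, where
\[
J(\Sigma,S)=\|S^{-1/2}(\Sigma-S)\Sigma^{-1/2}\|_F^2=\tr(\Sigma S^{-1})+\tr(S\Sigma^{-1})-2n .
\]
\end{definition}

The energy does not change if the same invertible affine map is applied to $p$ and $c$. For agnostic learning, we allow part of the mass of $p$ to be missing from $P$.

\begin{definition}[Presence]\label{def:present}
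A density $p$ is {\em $\alpha$-present} in $P$ if there is a probability density $r$ with $r\leq2p$ and $\alpha r\leq P$.
\end{definition}

Both inequalities pass to marginals. If $P\ge\alpha p$, we can take $r=p$.

\begin{proposition}[Finding References]\label{prop:main}
There is an algorithm that, given $\kappa\geq2$, $\alpha,\delta\in(0,1/2]$ and samples from a density $P$ on $\R^d$, outputs a list $\cL\subset\cG_d$ of size $O(\alpha^{-2}\log(d/\delta))$ with the following property. For each fixed $p\in\cG_d$ that is $\alpha$-present in $P$, with probability at least $1-\delta$ some $c\in\cL$ satisfies
\[
\cE(p,c)\leq E_0:=C_0\,\frac{\kappa\log(2/\alpha)}{\log\kappa},
\]
where $C_0$ is an absolute constant. The algorithm uses $d^{O(E_0+\kappa)}\polylog(1/\delta)$ samples and time.
\end{proposition}

\subsection{Squared-Polynomial Densities and their Properties}\label{ssec:fit}

\begin{definition}[Squared-Polynomial Densities]\label{def:H}
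For a finite list $\cL$ of Gaussians on $\R^n$, let $\cH(\cL,m)$ be the convex hull of the densities $f^2c$, where $c\in\cL$ and $f$ is a polynomial of degree at most $m$ with $\E_c[f^2]=1$.
\end{definition}

Let $M=|\cL|\binom{n+m}{m}\leq|\cL|(n+1)^m$. Let $u$ be the average of the $M$ densities $\phi_{c,a}^2c$ with $c\in\cL$ and $\deg\phi_{c,a}\leq m$. Then $u>0$, and Cauchy--Schwarz gives
\begin{equation}\label{eq:dom}
g\leq Mu\qquad\text{for all }g\in\cH(\cL,m).
\end{equation}

These densities are easy to compute with. We have $(f^2c)_t(y)=c_t(y)\,\E[f(X)^2\mid X+\sqrt t\,G=y]$ for $X\sim c$. The conditional law is Gaussian, with a mean that is affine in $y$. So the last factor is a polynomial in $y$, which can be written down in time $(n+1)^{O(m)}$. Thus we can evaluate $h_t$ and its derivatives for any explicitly given $h\in\cH(\cL,m)$. By~\eqref{eq:dom}, we can sample from $h$ by rejection from $u$. Sampling from $u$ reduces to sampling from the univariate densities $\phi_j^2\gamma$. By Fact~\ref{fact:mehler} with $z=1/3$ and $x=y$, these are at most $O(3^j)$ times the density of $N(0,2)$.

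We first show that small energy means small degree.

\begin{lemma}[Approximation]\label{lem:approx}
Let $p,c\in\cG_n$, $\zeta\in(0,1)$, and $m\geq2\cE(p,c)+4\kappa\log(2/\zeta)$. Then some $g\in\cH(\{c\},m)$ has $\dH(p,g)\leq\zeta$.
\end{lemma}

\begin{proof}
After an affine change of variables, $c=N(0,I)$ and $p$ is a product of Gaussians $p_a=N(\mu_a,\lambda_a)$ with $\lambda_a\in[1/\kappa,\kappa]$. Then $\cE(p,c)=\sum_a(J_a+\mu_a^2)$, where $J_a=\lambda_a+1/\lambda_a-2\leq\kappa$.

The function $\sqrt{p/c}$ has unit norm in $L^2(c)$. Let $W_j$ be the squared norm of its Hermite component of degree $j$. For $|z|<1$ we have $\sum_jW_jz^j=\prod_aZ_a(z)$, where $Z_a(z)$ is the integral of the kernel in Fact~\ref{fact:mehler} against $\sqrt{p_a(x)p_a(y)}$. In the variables $(x\pm y)/\sqrt2$, this is a product of two Gaussian integrals, and it equals
\[
Z_a(z)=\left(1-\frac{(z^2-1)J_a}{4}\right)^{-1/2}\exp\left(\frac{(z-1)\,\mu_a^2}{2\,(1+z-(z-1)\lambda_a)}\right).
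\]
The only possible singularities are at $z=\pm(\lambda_a+1)/(\lambda_a-1)$. They have modulus at least $(\kappa+1)/(\kappa-1)>1+1/\kappa$, so the power series identity also holds at $z=1+1/\kappa$. At this point, $(z^2-1)J_a/4\leq 3J_a/(4\kappa)\le3/4$ and $1+z-(z-1)\lambda_a\geq1$. By~\eqref{eq:elem}, $Z_a(z)\leq\exp((J_a+\mu_a^2)/\kappa)$. Since $\log z\geq1/(2\kappa)$,
\[
\sum_{j>m}W_j\leq\exp\left(\frac{\cE(p,c)}{\kappa}-\frac{m}{2\kappa}\right)\leq\frac{\zeta^2}4 .
\]
Let $f$ be the truncation of $\sqrt{p/c}$ to degree $m$, scaled to unit norm. Then $\int f\sqrt{cp}\geq1-\zeta^2/4$, and so $\dH(p,f^2c)^2\leq\|\sqrt p-f\sqrt c\|_{L^2}^2\leq\zeta^2/2$.
\end{proof}

Next we compute an approximate maximum likelihood estimate, in the sense of its first-order condition.

\begin{lemma}[Fitting]\label{lem:fit}
There is an algorithm {\tt Fit} that, given $\cH=\cH(\cL,m)$, $\eta\in(0,1]$, $\delta$ and samples from any $P$, runs in time $\poly(|\cL|,(n+1)^m,1/\eta,\log(1/\delta))$ and with probability at least $1-\delta$ outputs a positive $h\in\cH$ such that
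\begin{equation}\label{eq:kkt}
\E_P[g/h]\leq1+\eta\qquad\text{for all }g\in\cH .
\end{equation}
\end{lemma}

\begin{proof}
Let $\lambda=\eta/8$ and $R=M/\lambda$. We maintain $h=(1-\lambda)v+\lambda u$ with $v\in\cH$, starting from $v=u$. By~\eqref{eq:dom}, $0\leq g/h\leq R$ for all $g\in\cH$.

For $g=f^2c$, the quantity $\E_P[g/h]$ is a quadratic form in the unit coefficient vector of $f$. Its matrix has entries $\E_P[\phi_{c,a}\phi_{c,a'}c/h]$, which are means of random variables bounded by $R$. In each iteration we estimate all entries to error $\lambda/M$ from fresh samples, and compute the largest eigenvalue among the estimated matrices. If it is at most $1+7\lambda$, then~\eqref{eq:kkt} holds and we stop.

Otherwise, the eigenvector gives $g\in\cH$ with $\E_P[g/h]\geq1+6\lambda$, whereas $\E_P[v/h]\leq1/(1-\lambda)\leq1+2\lambda$. We replace $v$ by $(1-\theta)v+\theta g$, where $\theta=\lambda/R^2$. This multiplies $h$ by $1+y$, where $y=\theta(1-\lambda)(g-v)/h$ satisfies $|y|\leq\theta R\leq1/2$. Since $\log(1+y)\geq y-y^2$, the potential $\E_P\log(h/u)$ grows by at least $2\theta\lambda-\theta^2R^2=\lambda^2/R^2$. The potential always lies in $[\log\lambda,\log M]$, so there are at most $(R/\lambda)^2\log R$ updates. Hoeffding's inequality and a union bound over the iterations give the sample bound.
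\end{proof}

We use~\eqref{eq:kkt} in two ways. The first applies even when $P$ is far from $\cH$.

\begin{lemma}[Consequences of Optimality]\label{lem:kkt}
Suppose that $h$ satisfies~\eqref{eq:kkt} with $\eta\le1$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item Let $p$ be $\alpha$-present in $P$, and suppose that $\dH(p,g)\leq1/32$ for some $g\in\cH$. Then there is a probability density $r'$ with $r'\leq4p$, $r'\leq2P/\alpha$ and $r'\leq64h/\alpha$.
\item For every $g\in\cH$, we have $\dH(P,h)\leq6\,\dH(P,g)+\sqrt\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $r$ be as in Definition~\ref{def:present}. Then $\E_r[g/h]\leq2/\alpha$, so $\Pr_r[g>8h/\alpha]\leq1/4$. Where $p>2g$, we have $r\leq2p\leq4(p-g)$. Hence $\Pr_r[p>2g]\leq4\|p-g\|_{L^1}\leq1/4$. So the event $p\leq16h/\alpha$ has probability at least $1/2$ under $r$. Let $r'$ be $r$ conditioned on this event.

(ii) Let $e=\dH(P,g)$, $T=(g-h)/(g+h)$, and $\Delta=\int(g-h)^2/(g+h)$. Then $\dH(g,h)^2\leq\Delta$, $\int gT=\Delta/2$ and $\int gT^2\leq\Delta$. Pointwise, $T\leq(g/h-1)/2$, so $\int PT\leq\eta/2$. Writing $P-g=(\sqrt P-\sqrt g)^2+2\sqrt g\,(\sqrt P-\sqrt g)$ and using $|T|\leq1$, we get $|\int(P-g)T|\leq e^2+2e\sqrt\Delta$. Therefore $\Delta\leq\eta+2e^2+4e\sqrt\Delta$, which gives $\sqrt\Delta\leq5e+\sqrt\eta$. The triangle inequality completes the proof.
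\end{proof}

\subsection{Reading a Gaussian off the Score}\label{ssec:extract}

For a density $h$ on $\R^n$, define the even and odd parts of its smoothed score around $x$ by
\[
s^{\pm}(x,t,G)=\tfrac12\left(\nabla\log h_t(x+\sqrt t\,G)\pm\nabla\log h_t(x-\sqrt t\,G)\right).
\]
We will average over all noise levels in $[1,\kappa]$, which is what saves the factor $\log\kappa$. To this end, let
\[
\psi(\lambda)=\int_1^\kappa\frac{dt}{\lambda+t}=\log\frac{\lambda+\kappa}{\lambda+1}.
\]

\begin{lemma}\label{lem:psi}
If $I\preceq\Sigma,S\preceq\kappa I$, then $J(\Sigma,S)\leq\dfrac{64\,\kappa}{\log^2\kappa}\,\|\psi(\Sigma)-\psi(S)\|_F^2$.
\end{lemma}

\begin{proof}
Let $(\lambda_a,u_a)$ and $(\lambda'_b,v_b)$ be the eigenpairs of $\Sigma$ and $S$, and let $y_{ab}=\log(\lambda_a/\lambda_b')$. Then
\begin{align*}
J(\Sigma,S)&=\sum_{a,b}(u_a\cdot v_b)^2\,(2\cosh y_{ab}-2),\\
\|\psi(\Sigma)-\psi(S)\|_F^2&=\sum_{a,b}(u_a\cdot v_b)^2\,(\psi(\lambda_a)-\psi(\lambda'_b))^2 .
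\end{align*}
The ratio $(2\cosh y-2)/y^2$ increases with $|y|$, and $|y_{ab}|\leq\log\kappa$. So $2\cosh y_{ab}-2\leq\kappa y_{ab}^2/\log^2\kappa$. On $[1,\kappa]$ we have $-\lambda\psi'(\lambda)=\frac{\lambda(\kappa-1)}{(\lambda+1)(\lambda+\kappa)}\geq\frac18$, so $|\psi(\lambda_a)-\psi(\lambda'_b)|\geq|y_{ab}|/8$.
\end{proof}

\begin{center}
\fbox{\parbox{0.94\textwidth}{
{\bf Procedure} {\tt Extract}

{\bf Input:} A density $h$ on $\R^n$ and two points $x,x'\in\R^n$.

{\bf Output:} A Gaussian in $\cG_n$.
\begin{enumerate}[leftmargin=*]
\item Let $N=\lceil20n^2\kappa^2\rceil$. For $l\in[N]$, independently draw $G_l\sim N(0,I)$ and $t_l$ with density $1/(t\log\kappa)$ on $[1,\kappa]$. Set
\[ A=-\frac{\log\kappa}{N}\sum_{l=1}^N\sqrt{t_l}\;s^-(x,t_l,G_l)\,G_l^\top . \]
\item Clip the eigenvalues of $(A+A^\top)/2$ to $[\psi(\kappa),\psi(1)]$, apply $\psi^{-1}$, and call the result $S$.
\item Draw $G\sim N(0,I)$ and $t$ uniform in $[\sqrt\kappa,2\sqrt\kappa]$. Set $\nu=x'+(S+tI)\,s^+(x',t,G)$.
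\item Return $N(\nu,S)$.
\end{enumerate}}}
\end{center}

\begin{lemma}[Extraction]\label{lem:extract}
Let $p=N(\mu,\Sigma)\in\cG_n$, let $h$ have finite second moments, and let $r$ be a probability density with $r\leq4p$ and $r\leq e^Lh$, where $L\geq2$. If $x,x'\sim r$ are independent, then with probability at least $1/2$ the output $c$ of {\tt Extract} satisfies $\cE(p,c)=O(\kappa L/\log\kappa)$.
\end{lemma}

\begin{proof}
Let $e_t(y)=\nabla\log h_t(y)+(\Sigma+tI)^{-1}(y-\mu)$ be the difference between the scores of $h_t$ and $p_t$. Both $\KL(r\|h)$ and $\KL(r\|p)$ are at most $L$. Comparing each score with that of $r_t$ and applying Fact~\ref{fact:db} twice, we get
\begin{equation}\label{eq:score}
\int_0^\infty\E_{r_t}\|e_t\|_2^2\,dt\leq8L .
\end{equation}
Define $e^\pm$ from $e_t$ in the same way as $s^\pm$ from $\nabla\log h_t$. Then
\[
s^-(x,t,G)=-\sqrt t\,(\Sigma+tI)^{-1}G+e^-,\qquad s^+(x',t,G)=-(\Sigma+tI)^{-1}(x'-\mu)+e^+ .
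\]
For fixed $t$, the points $x\pm\sqrt t\,G$ and $x'\pm\sqrt t\,G$ all have law $r_t$, so $\E\|e^\pm\|_2^2\leq\E_{r_t}\|e_t\|_2^2$. We now use Markov's inequality five times, each with failure probability at most $1/10$.

{\em The covariance.} We have $A=A_0-A_1$, where
\[
A_0=\frac{\log\kappa}{N}\sum_lt_l(\Sigma+t_lI)^{-1}G_lG_l^\top,\qquad
A_1=\frac{\log\kappa}{N}\sum_l\sqrt{t_l}\,e_l^-G_l^\top .
\]
The matrix $A_0$ is an average of independent terms with mean $\psi(\Sigma)$, and $\E\|A_0-\psi(\Sigma)\|_F^2\leq3n^2\log^2(\kappa)/N\leq1$. So we may assume that $\|A_0-\psi(\Sigma)\|_F^2\leq10$. Next,
\[
\|A_1\|_F^2\leq\Big\|\frac1N\sum_lG_lG_l^\top\Big\|\cdot\frac{\log^2\kappa}{N}\sum_lt_l\|e_l^-\|_2^2 .
\]
We may assume that the first factor is at most $2$, because $\E\|\frac1N\sum_lG_lG_l^\top-I\|_F^2=n(n+1)/N\leq1/10$. By~\eqref{eq:score}, the second factor has mean at most $8L\log\kappa$, so we may assume that it is at most $80L\log\kappa$.

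Step 2 projects $A$, in Frobenius norm, onto a convex set that contains $\psi(\Sigma)$. Therefore $\|\psi(S)-\psi(\Sigma)\|_F^2=O(L\log\kappa)$, and Lemma~\ref{lem:psi} gives $J(\Sigma,S)=O(\kappa L/\log\kappa)$.

{\em The mean.} Substituting the formula for $s^+$, we find
\[
S^{-1/2}(\nu-\mu)=B\,\Sigma^{-1/2}(x'-\mu)+S^{-1/2}(S+tI)\,e^+,
\]
where $B=S^{-1/2}(\Sigma-S)\Sigma^{-1/2}\cdot\Sigma(\Sigma+tI)^{-1}$. Note that $\|B\|_F^2\leq J(\Sigma,S)$. The point $x'$ is independent of $S$ and $t$, and its density is at most $4p$. So, given $S$ and $t$, the first term has mean square at most $4J(\Sigma,S)$, and we may assume that its squared norm is at most $40J(\Sigma,S)$.

For the second term, $\|S^{-1/2}(S+tI)\|^2\leq\max_{1\le\lambda\le\kappa}(\lambda+t)^2/\lambda\leq10\kappa$. By~\eqref{eq:score}, $\E\|e^+\|_2^2\leq8L/\sqrt\kappa$. So we may assume that this term has squared norm $O(\sqrt\kappa\,L)=O(\kappa L/\log\kappa)$.
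\end{proof}

\subsection{Algorithm and Analysis}\label{ssec:alg}

We write $q^{(n)}$ for the marginal of $q$ on the first $n$ coordinates. If $p\in\cG_d$, then $p^{(n)}\in\cG_n$. One more coordinate changes the energy only slightly.

\begin{lemma}[Extension]\label{lem:extend}
Let $p=N(\mu,\Sigma)\in\cG_n$, $c\in\cG_{n-1}$ and $a\in\R$. Then
\[ \cE(p,c\otimes N(a,1))\leq\cE(p^{(n-1)},c)+2\kappa+(a-\mu_n)^2 . \]
\end{lemma}

\begin{proof}
Let $\Sigma'$ and $S'$ be the covariances of $p^{(n-1)}$ and $c$, and let $S=S'\oplus1$. The mean term grows by $(a-\mu_n)^2$, and $\tr(\Sigma S^{-1})=\tr(\Sigma'S'^{-1})+\Sigma_{nn}$ with $\Sigma_{nn}\leq\kappa$. By the block inversion formula, $\Sigma^{-1}=(\Sigma'^{-1}\oplus0)+vv^\top$ for some vector $v$. Since $vv^\top\preceq\Sigma^{-1}\preceq I$, we get $\tr(S\Sigma^{-1})=\tr(S'\Sigma'^{-1})+v^\top Sv\leq\tr(S'\Sigma'^{-1})+\kappa$.
\end{proof}

Choose $C_0$ so that $E_0$ is at least the bound of Lemma~\ref{lem:extract} for $L=\log(64/\alpha)$.

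\begin{center}
\fbox{\parbox{0.94\textwidth}{
{\bf Algorithm} {\tt Find-References}

{\bf Input:} Parameters $\kappa,\alpha,\delta$ and samples from $P$.

{\bf Output:} A list of Gaussians in $\cG_d$.
\begin{enumerate}[leftmargin=*]
\item Let $T=\lceil8\alpha^{-2}\log(3d/\delta)\rceil$ and $m=\lceil2(E_0+6\kappa)+4\kappa\log64\rceil$. Let $\cL_0$ consist of the unique distribution on $\R^0$.
\item For $n=1$ to $d$, using fresh samples in every step:
\begin{enumerate}
\item Let $a_1,\ldots,a_T$ be the $n$-th coordinates of $T$ samples. Let $\cL_n'$ consist of the Gaussians $c\otimes N(a_j,1)$ with $c\in\cL_{n-1}$ and $j\in[T]$.
\item Run {\tt Fit} on $P^{(n)}$ and $\cH(\cL_n',m)$, with $\eta=1$ and failure probability $\delta/(3d)$. Call the result $h$.
\item Run {\tt Extract}$(h,x,x')$ on $T$ independent pairs of samples $x,x'\sim P^{(n)}$. Let $\cL_n$ be the list of outputs.
\end{enumerate}
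\item Return $\cL_d$.
\end{enumerate}}}
\end{center}

\paragraph{Proof of Proposition~\ref{prop:main}}
Fix $p=N(\mu,\Sigma)\in\cG_d$, and let $r$ witness that it is $\alpha$-present in $P$. Then $p^{(n)}$ is $\alpha$-present in $P^{(n)}$ for every $n$. We show by induction that, except with probability $n\delta/d$, some $c\in\cL_n$ has $\cE(p^{(n)},c)\leq E_0$. This is trivial for $n=0$. Suppose that $\cL_{n-1}$ contains such a reference.

Since $r\leq2p$, a sample $x\sim r$ has $(x_n-\mu_n)^2\leq4\kappa$ with probability at least $1/2$. A sample from $P$ therefore has this property with probability at least $\alpha/2$. By Lemma~\ref{lem:extend}, except with probability $\delta/(3d)$, some $c\in\cL_n'$ has $\cE(p^{(n)},c)\leq E_0+6\kappa$. By Lemma~\ref{lem:approx}, $\cH(\cL_n',m)$ then contains a density within Hellinger distance $1/32$ of $p^{(n)}$.

If {\tt Fit} succeeds, Lemma~\ref{lem:kkt}(i) gives a density $r'$ with $r'\leq4p^{(n)}$, $r'\leq64h/\alpha$ and $P^{(n)}\geq(\alpha/2)r'$. By the last inequality, we can regard a pair of samples from $P^{(n)}$ as a pair of samples from $r'$ with probability $\alpha^2/4$. By Lemma~\ref{lem:extract}, each call to {\tt Extract} returns a reference of energy at most $E_0$ with probability at least $\alpha^2/8$. All $T$ calls fail with probability at most $\delta/(3d)$. This completes the induction.

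Every list has size at most $T^2$, so the total cost is $\poly(T)\,d^{O(m)}$. Since $\kappa/\log\kappa\geq1$, we have $1/\alpha\leq2^{O(m)}$, and the claimed bound follows. \qed

\section{Learning Theory Applications}\label{sec:apps}

Section~\ref{ssec:cond} treats well-conditioned mixtures. Section~\ref{ssec:aff} uses that algorithm as a subroutine for mixtures with comparable covariances. Section~\ref{ssec:sq} proves the lower bound.

\subsection{Learning Well-Conditioned Mixtures}\label{ssec:cond}

\paragraph{Problem Setup}
The learner receives samples from an arbitrary density $P$ on $\R^d$. It must output a density that is almost as close to $P$ as any $\kappa$-conditioned $k$-GMM. Theorem~\ref{thm:cond-inf} is the case $P=F$ of the following result.

\begin{theorem}[Agnostic Learning of Well-Conditioned GMMs]\label{thm:cond}
There is an algorithm that, given $k,\kappa,\eps,\delta$ and samples from $P$, uses $d^{O(m^*)}\polylog(1/\delta)$ samples and time, and outputs a squared-polynomial density $h$. For every $\kappa$-conditioned $k$-GMM $F$, with probability at least $1-\delta$,
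\[ \dH(P,h)\leq30\,\dH(P,F)+\eps . \]
\end{theorem}

\begin{proof}
Write $F=\sum_iw_ip_i$ and $e=\dH(P,F)$. We prove the bound with $19\eps$ in place of $\eps$, which suffices.

{\em Most components are present.} Let $\Omega=\{x:P(x)\geq F(x)/4\}$. Outside $\Omega$ we have $(\sqrt F-\sqrt P)^2\geq F/4$, so $F(\Omega^c)\leq4e^2$. Call $i$ {\em good} if $w_i\geq\eps^2/k$ and $p_i(\Omega)\geq1/2$. The other components have total weight $W\leq\eps^2+8e^2$. If no component is good, then $30e>\sqrt2$ and there is nothing to prove. Otherwise, let $F'$ be the mixture of the good components, renormalized. Since $F\geq(1-W)F'$, we have $\dH(F,F')^2\leq2W$, and so $\dH(P,F')\leq5e+2\eps$.

For good $i$, let $r$ be $p_i$ conditioned on $\Omega$. Then $r\leq2p_i$ and $r\leq8P/w_i$. So $p_i$ is $\alpha$-present in $P$ for $\alpha=\eps^2/(8k)$.

{\em Finding the scales.} Fix a good $i$ and let $\sigma^2=\lambda_{\min}(\Sigma_i)$. For two points $x,x'$, let $D=|x_1-x_1'|$. If $x,x'\sim p_i$, then $D/\sqrt{2(\Sigma_i)_{11}}$ lies outside $[1/16,2]$ with probability at most $1/10$. Hence, for $x,x'\sim r$, we have $\sigma/12\leq D\leq3\sqrt\kappa\,\sigma$ with probability at least $1/2$. In that case, one of the $O(\log\kappa)$ powers of two in $[D/(6\sqrt\kappa),12D]$ lies in $[\sigma/2,\sigma]$. We collect these powers of two for $O(\alpha^{-2}\log(k/\delta))$ pairs of samples from $P$. Except with probability $\delta/3$, for every good $i$ the collection contains some $s$ with $I\preceq\Sigma_i/s^2\preceq4\kappa I$.

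{\em The final fit.} For every $s$ in the collection, run {\tt Find-References} on the samples divided by $s$, with parameters $4\kappa$, $\alpha$ and $\delta/(3k)$. Scale the outputs back, and let $\cL$ be the union of the lists. Apply Proposition~\ref{prop:main} and Lemma~\ref{lem:approx} to each good component at its own scale. For a suitable
\[ m=O\left(\frac{\kappa\log(2/\alpha)}{\log\kappa}+\kappa\log\frac2\eps\right)=O(m^*), \]
and except with probability $\delta/3$, every good $p_i$ is within Hellinger distance $\eps$ of $\cH(\cL,m)$. By convexity, so is $F'$. Hence some $g\in\cH(\cL,m)$ has $\dH(P,g)\leq5e+3\eps$. Run {\tt Fit} on this class with $\eta=\eps^2$ and failure probability $\delta/3$. By Lemma~\ref{lem:kkt}(ii), the output satisfies $\dH(P,h)\leq30e+19\eps$.

Each of $k$, $\kappa$ and $1/\eps$ is at most $2^{O(m^*)}$, which gives the stated complexity.
\end{proof}

\subsection{Learning Mixtures with Comparable Covariances}\label{ssec:aff}

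\paragraph{Problem Setup}
The target is $F=\sum_{i=1}^kw_iN(\mu_i,\Sigma_i)$ with $w_i\geq w$ and $\Sigma_0\preceq\Sigma_i\preceq\kappa\Sigma_0$ for all $i$. The matrix $\Sigma_0$ satisfies $2^{-b}I\preceq\Sigma_0\preceq2^bI$ for a positive integer $b$. The learner knows $k,w,\kappa$ and $b$, but not $\Sigma_0$. Note that $k\le1/w$.

\begin{theorem}[Learning GMMs with Comparable Covariances]\label{thm:aff}
Let $\ell=\log(db/(w\eps))$. There is an algorithm that uses $d^{O(\kappa^{10}\ell^3)}$ samples and time, and with probability at least $9/10$ outputs a density $h$ with $\dH(F,h)\leq\eps$.
\end{theorem}

We first show that the Hessians of the log-density carry enough information about the covariances. We then show how to combine them into one matrix.

\paragraph{Curvature of a Mixture}
Let $Q=\sum_{i=1}^kw_iq_i$ with $q_i=N(\mu_i,\Gamma_i)$. Let $\pi_i=w_iq_i/Q$ and $s_i=\nabla\log q_i$. Differentiating twice gives $H:=-\nabla^2\log Q=A-C$, where
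\[
A=\sum_i\pi_i\Gamma_i^{-1},\qquad C=\frac12\sum_{i,j}\pi_i\pi_j(s_i-s_j)(s_i-s_j)^\top\succeq0 .
\]

\begin{lemma}[Curvature]\label{lem:curv}
Suppose that $w_i\geq w$ and $\Gamma\preceq\Gamma_i\preceq\kappa\Gamma$ for all $i$. Then $\Gamma^{-1}/\kappa\preceq A(y)\preceq\Gamma^{-1}$ for all $y$. Moreover, for $y\sim Q$:
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item $\E\exp(\tr(\Gamma C(y))/32)\leq k$.
\item For every $v\in\R^d$, we have $v^\top H(y)v\geq v^\top\Gamma^{-1}v/(8\kappa)$ with probability at least $\beta:=w(w/8)^{8\kappa}/(32\kappa)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bounds on $A$ are immediate. For the rest, change coordinates so that $\Gamma=I$.

(i) We claim that for all $i,j$,
\begin{equation}\label{eq:pair}
\int\sqrt{q_iq_j}\,\exp\left(\|s_i-s_j\|_2^2/64\right)\leq1 .
\end{equation}
Choose affine coordinates $z$ in which $\sqrt{q_iq_j}$ is proportional to $\gamma(z)$ and both covariances are diagonal. Then $q_i$ and $q_j$ are proportional to $\prod_a\exp(-(1\pm e_a)z_a^2/2\pm b_az_a)$, for some $e_a\in(-1,1)$ and $b_a\in\R$. Computing the normalizing constants gives
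\[
\int\sqrt{q_iq_j}=\prod_a(1-e_a^2)^{1/4}\exp\left(-\frac{b_a^2}{2(1-e_a^2)}\right)\leq\prod_a\exp\left(-\frac{e_a^2}4-\frac{b_a^2}2\right).
\]
The map $y\mapsto z$ is a contraction, because $(\Gamma_i^{-1}+\Gamma_j^{-1})/2\preceq I$. Hence
\[ \|s_i-s_j\|_2^2\leq\|\nabla_z\log(q_i/q_j)\|_2^2=4\sum_a(b_a-e_az_a)^2\leq8\sum_a(b_a^2+e_a^2z_a^2). \]
By~\eqref{eq:elem}, $\E_{z\sim\gamma}\exp(\|s_i-s_j\|_2^2/64)\leq\prod_a\exp(b_a^2/8+e_a^2/4)$. Multiplying the two bounds proves~\eqref{eq:pair}.

By Jensen's inequality, $\exp(\tr C/32)\leq\sum_{i,j}\pi_i\pi_j\exp(\|s_i-s_j\|_2^2/64)$. Also, $Q\pi_i\pi_j\leq Q\sqrt{\pi_i\pi_j}=\sqrt{w_iw_jq_iq_j}$. So the expectation in (i) is at most $\sum_{i,j}\sqrt{w_iw_j}\leq k$.

(ii) We may assume that $\|v\|_2=1$. Let $i$ maximize $v\cdot\mu_i$, let $X\sim q_i$, and let $a=\sqrt{8\kappa\log(8/w)}$. Since $q_i\leq Q/w$,
\[
\E\frac{Q(X-av)}{Q(X)}\leq\frac1w,\qquad
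\E\left[\mathbf 1_{\{v\cdot X\geq v\cdot\mu_i\}}\frac{Q(X+av)}{Q(X)}\right]\leq\frac{\Pr_Q[v\cdot y\geq v\cdot\mu_i+a]}{w}\leq\frac{e^{-a^2/(2\kappa)}}{w}.
\]
By Markov's inequality, with probability at least $1/2-1/8-1/8=1/4$,
\[
\log Q(X+av)+\log Q(X-av)-2\log Q(X)\leq2\log\frac8w-\frac{a^2}{2\kappa}=-\frac{a^2}{4\kappa}.
\]
The left side equals $-a^2\,\E_\tau[v^\top H(X+\tau v)v]$, where $\tau$ has the triangular density on $[-a,a]$. Let $B=\{y:v^\top H(y)v\geq1/(8\kappa)\}$. Since $H\preceq I$, each such $X$ has $\Pr_\tau[X+\tau v\in B]\geq1/(8\kappa)$. So $\Pr_X[X+\tau v\in B]\geq1/(32\kappa)$ for some fixed $\tau\in[-a,a]$. The likelihood ratio of $X+\tau v$ to $X$ has second moment $\exp(\tau^2v^\top\Gamma_i^{-1}v)\leq e^{a^2}$. By Cauchy--Schwarz, $q_i(B)\geq e^{-a^2}/(32\kappa)^2$, and so $Q(B)\geq\beta$.
\end{proof}

\paragraph{Combining the Hessians}
The Hessians may be indefinite, and an arbitrary common upper bound for them may be far too large in some directions. The next lemma shows that an approximate stationary point of the determinant does not have this defect.

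\begin{lemma}[A Small Common Upper Bound]\label{lem:john}
Let $B_0,\ldots,B_N$ be given symmetric $d\times d$ matrices, and let $\cK=\{K:K\succeq B_l\text{ for all }l\}$. Suppose that for some unknown $K_*\succ0$, and some $L\geq1$ and $\rho\in(0,1]$:
\begin{enumerate}[label=(\alph*),nosep]
\item $-LK_*\preceq B_l\preceq K_*$ for all $l$;
\item $\tr(I-K_*^{-1}B_0)\leq L$;
\item every $K\in\cK$ satisfies $K\succeq\rho K_*$.
\end{enumerate}
Given $K_0\in\cK$ with $K_0\preceq RK_*$, one can find $K\in\cK$ with $K\preceq(33L^2/\rho)K_*$ by solving $O(d\log(2R/\rho))$ semidefinite programs to additive error $1/8$.
\end{lemma}

\begin{proof}
Start from $K=K_0$. Find $K'\in\cK$ that minimizes $\tr(K^{-1}K')$ up to error $1/8$. If the value is below $d-1/8$, replace $K$ by $K'$ and repeat. Since $\log\det(K^{-1}K')\leq\tr(K^{-1}K')-d$, each replacement lowers $\log\det K$ by at least $1/8$. With (c), this bounds the number of iterations. At termination,
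\begin{equation}\label{eq:stat}
\tr(K^{-1}K')\geq d-1/4\qquad\text{for all }K'\in\cK .
\end{equation}

For the analysis, change coordinates so that $K_*=I$. Let $\theta=1/(8(1+L/\rho))$ and
\[
K'=\left((1-\theta)(K+LI)^{-1}+\theta(1+L)^{-1}I\right)^{-1}-LI .
\]
We claim that $K'\in\cK$. Fix $l$ and let $Z=B_l+LI\succeq0$. For $X\succ0$, the condition $X\succeq Z$ is equivalent to $Z^{1/2}X^{-1}Z^{1/2}\preceq I$, which is convex in $X^{-1}$. It holds for $X=K+LI$ and for $X=(1+L)I$, and hence for $X=K'+LI$.

Let $\lambda_j$ be the eigenvalues of $K$, and let $y_j=\theta(\lambda_j-1)/(1+L)$. Then $K'$ has the same eigenvectors, with eigenvalues $\lambda_j-(\lambda_j+L)y_j/(1+y_j)$. So~\eqref{eq:stat} reads
\[
\sum_j\left(1+\frac L{\lambda_j}\right)\frac{y_j}{1+y_j}\leq\frac14 .
\]
Since $I-K\preceq I-B_0$ and $I-B_0\succeq0$, condition (b) gives $\sum_{\lambda_j<1}(1-\lambda_j)\leq L$. Hence the negative $y_j$ sum to at least $-\theta\geq-1/2$. As $\lambda_j\geq\rho$, the negative terms in the display sum to at least $-2\theta(1+L/\rho)=-1/4$. Every positive term is therefore at most $1/2$. This forces $y_j\leq1$, that is, $\lambda_j\leq1+(1+L)/\theta\leq33L^2/\rho$.
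\end{proof}

\paragraph{Proof of Theorem~\ref{thm:aff}}
Let $\delta=1/(100b)$, let $\beta$ be as in Lemma~\ref{lem:curv}, and let $N$ be a sufficiently large constant multiple of $(d^2/\beta)\log(1/(\beta\delta))$. Set
\[
L=1+32\kappa\log\frac{k(N+1)}\delta,\qquad\rho=\frac1{16\kappa^2},\qquad\Lambda=\frac{132L^2}{\rho^2}.
\]
Then $\log N=O(\kappa\ell)$, $L=O(\kappa^2\ell)$ and $\Lambda=O(\kappa^8\ell^2)$. For $t=2^b,2^{b-1},\ldots,2^{-b}$ in turn, we compute a matrix $S$ with
\begin{equation}\label{eq:inv}
S\preceq\Sigma_0+tI\preceq\Lambda S .
\end{equation}
For $t=2^b$, take $S=tI$. We now describe the round that passes from $t$ to $t/2$.

Let $Q=F_t*N(0,S)$ and $\Gamma=\Sigma_0+tI+S$. We can sample from $Q$, it satisfies the hypotheses of Lemma~\ref{lem:curv}, and $S\preceq\Gamma\preceq2\Lambda S$. Draw $y_0,\ldots,y_N\sim Q$. By Lemma~\ref{lem:curv}(i), except with probability $\delta$,
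\begin{equation}\label{eq:trace}
\kappa\tr(\Gamma C(y_l))\leq L-1\qquad\text{for all }l .
\end{equation}
The events in Lemma~\ref{lem:curv}(ii) are preimages under $H$ of halfspaces, so they form a class of VC dimension at most $d^2+1$. A sample of size $N$ meets every set of probability at least $\beta$ in such a class, except with probability $\delta$~\cite{BEHW89}. Thus we may assume that
\begin{equation}\label{eq:net}
\text{for every $v$ there is $l\geq1$ with }v^\top H(y_l)v\geq v^\top\Gamma^{-1}v/(8\kappa).
\end{equation}

{\em Estimating the Hessians.} In this step we use coordinates in which $S$ is the identity. By~\eqref{eq:inv}, the mixture $F_t$ is $\kappa\Lambda$-conditioned in these coordinates. Theorem~\ref{thm:cond} gives $h$ with $\|h-F_t\|_{L^1}\leq2\eta$, except with probability $\delta$, where $\eta$ is chosen below. For $j=0,1,2$, let $M_j(y)=\E[F_t(y-G)\,G^{\otimes j}]$. Then $M_0=Q$ and
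\[ H=I-M_2/M_0+M_1M_1^\top/M_0^2 . \]
Define $M_j'$ and $H'$ in the same way from $h$. We can evaluate $H'$, since it equals $-\nabla^2\log(h*\gamma)$. We have $\int\|M_j\|_F\leq d$ and $\int\|M_j-M_j'\|_F\leq2\eta d$. Let $a=6d(N+1)/\delta$. By Markov's inequality, except with probability $\delta$, all the points $y_l$ satisfy $\|M_j\|_F\leq aM_0$ and $\|M_j-M'_j\|_F\leq2\eta aM_0$ for $j=0,1,2$. If $\eta\leq1/(4a)$, this gives $\|H(y_l)-H'(y_l)\|=O(\eta a^3)$. We choose $\eta$ to make this at most $\xi=1/(64\kappa d\Lambda)$, which is possible with $\log(1/\eta)=O(\kappa\ell)$.

Back in the original coordinates, let $\widehat H_l=H'(y_l)-\xi S^{-1}$. Since $S^{-1}\preceq2\Lambda\Gamma^{-1}$,
\begin{equation}\label{eq:hess}
H(y_l)-\frac{\Gamma^{-1}}{16\kappa d}\preceq\widehat H_l\preceq H(y_l).
\end{equation}

{\em Updating $S$.} We apply Lemma~\ref{lem:john} with $B_0=\widehat H_0$, $B_l=\widehat H_l/\kappa$ for $l\geq1$, and $K_*=A(y_0)$. Recall that $\Gamma^{-1}/\kappa\preceq K_*\preceq\Gamma^{-1}$. The upper bounds in (a) hold because $H(y_0)\preceq K_*$ and $H(y_l)\preceq\Gamma^{-1}\preceq\kappa K_*$. By~\eqref{eq:trace}, $\tr(K_*^{-1}C(y_l))\leq L-1$, and in particular $C(y_l)\preceq(L-1)K_*$. The error term in~\eqref{eq:hess} is at most $K_*/(16d)$. These facts give the lower bounds in (a), and also (b). By~\eqref{eq:net} and~\eqref{eq:hess}, every $K\in\cK$ satisfies $K\succeq\rho\Gamma^{-1}$, which implies (c). We start from $K_0=S^{-1}$, for which $K_*\preceq K_0\preceq2\kappa\Lambda K_*$.

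The lemma returns $K$ with $\rho\Gamma^{-1}\preceq K\preceq(33L^2/\rho)\Gamma^{-1}$. By~\eqref{eq:inv}, $\Gamma/4\preceq\Sigma_0+(t/2)I\preceq\Gamma$. So the new matrix $S=\rho K^{-1}/4$ satisfies~\eqref{eq:inv} for $t/2$, with the same $\Lambda$.

{\em The final step.} Each of the $2b$ rounds fails with probability at most $4\delta$. For $t=2^{-b}$ we have $\Sigma_0\preceq\Sigma_0+tI\preceq2\Sigma_0$, so $F$ itself is $2\kappa\Lambda$-conditioned after applying $S^{-1/2}$. We call Theorem~\ref{thm:cond} once more, with error $\eps$ and failure probability $1/100$. In every call, the exponent~\eqref{eq:mstar} is $O(\kappa\Lambda\cdot\kappa\ell)=O(\kappa^{10}\ell^3)$. The remaining work is within the same bound. \qed

\subsection{A Matching Statistical Query Lower Bound}\label{ssec:sq}

\paragraph{Problem Setup}
An SQ algorithm with tolerance $\tau$ has no samples. It adaptively chooses functions $q:\R^d\to[-1,1]$, and for each one it receives an adversarially chosen value within $\tau$ of $\E_F[q]$.

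\begin{theorem}[SQ Lower Bound for Well-Conditioned GMMs]\label{thm:sq}
There are absolute constants $C_1,c_1>0$ such that the following holds. Let $\kappa\geq C_1$, $\eps\leq1/C_1$, $k\geq\kappa\log(1/\eps)$ and $d\geq(m^*)^{C_1}$. Any SQ algorithm with tolerance $d^{-c_1m^*}$ that learns $\kappa$-conditioned $k$-GMMs on $\R^d$ to total variation error $\eps$, with probability at least $2/3$, makes $2^{\Omega(d^{1/4})}$ queries.
\end{theorem}

We build a low-dimensional mixture that matches $\Omega(m^*)$ Gaussian moments, and then hide it in a random subspace. The building block is a square wave with its low-degree part removed.

\begin{lemma}[Corrected Square Wave]\label{lem:wave}
Let $m$ be a positive integer, $\omega=\sqrt{40m}$, and $f_0(x)=\operatorname{sign}\sin(\omega x)$. There is $f:\R\to[-1,1]$, orthogonal in $L^2(\gamma)$ to all polynomials of degree less than $m$, such that $ff_0\geq0.998$ almost everywhere.
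\end{lemma}

\begin{proof}
We have $|\E[\sin(aG)\phi_j(G)]|^2\leq e^{-a^2}a^{2j}/j!$. By the Poisson tail bound, the sum of these numbers over $j<m$ is at most $2^me^{-a^2/2}$. Since $f_0(x)=\frac4\pi\sum_{l\text{ odd}}\sin(l\omega x)/l$, the part of $f_0$ of degree less than $m$ has norm at most $2\cdot2^{m/2}e^{-10m}$. A polynomial $q$ of degree less than $m$ satisfies $\|q\|_{L^2(\gamma)}\leq3^m\|q\|_{L^1(\gamma)}$, by hypercontractivity and H\"older's inequality~\cite{OD14}. Hence $|\E[f_0q]|\leq10^{-3}\|q\|_{L^1(\gamma)}$. By the Hahn--Banach theorem, there is $f_1$ with $|f_1|\leq10^{-3}$ and $\E[f_1q]=\E[f_0q]$ for all such $q$. Take $f=(f_0-f_1)/(1+10^{-3})$.
\end{proof}

\begin{lemma}[Moment Matching]\label{lem:instance}
Under the hypotheses of Theorem~\ref{thm:sq}, there are integers $n\leq m^*$ and $M=\Theta(m^*)$, a mixture $A$ of at most $k$ Gaussians on $\R^n$ with covariance $I/\kappa$, and a function $T:\R^n\to[-1,1]$ such that:
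\begin{enumerate}[label=(\roman*),nosep]
\item $A$ and $\gamma$ have the same moments of degree less than $M$;
\item $\int A^2/\gamma\leq2^{O(M)}$;
\item $\E_A[T]-\E_\gamma[T]\geq10\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho=\sqrt{1-1/\kappa}$. We take $A$ to be the law of $Y=\rho X+G/\sqrt\kappa$, where $X$ has a law $\pi$ to be chosen. We first find a continuous $\pi\leq2^n\gamma$ that matches the moments of $\gamma$ of degree less than $M$ and for which (iii) holds. We then make $\pi$ discrete.

{\em Case 1: $\log k/\log\kappa<\log(1/\eps)$.} Let $n=1$ and $M=m=\lfloor\kappa\log(1/\eps)/100\rfloor$. With $f$ from Lemma~\ref{lem:wave}, let $\pi=(1+f)\gamma$ and $T(y)=\sin(\omega y/\rho)$. Then $\E_\gamma[T]=0$, while
\[
\E_A[T]=e^{-\omega^2/(2\rho^2\kappa)}\,\E_\gamma[f(x)\sin(\omega x)]\geq\tfrac14e^{-\omega^2/\kappa}\geq\tfrac14\eps^{0.4}\geq10\eps .
\]

{\em Case 2: $\log k/\log\kappa\geq\log(1/\eps)$.} Let $n=\lfloor\log k/(2\log\kappa)\rfloor\ge1$, $m=\lfloor c\kappa\rfloor$ for a small constant $c$, and $M=\lceil mn/10\rceil$. By the Gilbert--Varshamov bound, there is a binary linear code $\cC$ of length $n$ and dimension at least $n/2$ whose nonzero words have weight more than $n/10$. View its words as subsets of $[n]$, and the words of the dual code $\cC^\perp$ as sign vectors. Draw $\sigma\in\cC^\perp$ uniformly, and then draw the $X_j$ independently with densities $(1+\sigma_jf)\gamma$. The law of $X$ is
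\[
\pi(x)=\gamma(x)\sum_{V\in\cC}\prod_{j\in V}f(x_j).
\]
The term of a nonempty $V$ is orthogonal to all polynomials of degree less than $m|V|$, and $m|V|\geq M$. So $\pi$ matches the required moments.

Let $\widehat\sigma_j=f_0(Y_j/\rho)$. By Lemma~\ref{lem:wave}, $\Pr[f_0(X_j)\neq\sigma_j]\leq10^{-3}$. The values $f_0(X_j)$ and $\widehat\sigma_j$ can differ only if $X_j$ is within $|G_j|/(\rho\sqrt\kappa)$ of a zero of $\sin(\omega x)$. This has probability $O(\omega/\sqrt\kappa)$, which is at most $10^{-3}$ for small $c$. Let $T(Y)$ be the indicator that $\widehat\sigma$ is within Hamming distance $n/50$ of $\cC^\perp$. By Markov's inequality, $\E_A[T]\geq0.9$. If instead $Y\sim\gamma$, then $\widehat\sigma$ is uniform. A Hamming ball of radius $n/50$ has at most $2^{0.15n}$ points, so $\E_\gamma[T]\leq2^{-0.35n}\leq0.8$. This gives (iii).

{\em Discretization.} Let $\chi(x)=\int N(\rho x,I/\kappa)^2/\gamma$. By Jensen's inequality, $\int A^2/\gamma\leq\E_\pi[\chi]$ for every law $\pi$. In one dimension, Mehler's formula gives $\chi(x)=\sum_j\rho^{2j}\phi_j(x)^2$. So $\E_\gamma[\chi]=\kappa^n$, and our $\pi$ has $\E_\pi[\chi]\leq(2\kappa)^n=2^{O(M)}$.

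By the Richter--Tchakaloff theorem~\cite{BT06}, for any probability measure and any $s$ integrable functions, some probability measure with at most $s+1$ atoms gives these functions the same means. Apply this to $\pi$, with the nonconstant monomials of degree less than $M$, the function $\chi$, and the function $x\mapsto\E[T(\rho x+G/\sqrt\kappa)]$. The resulting $A$ satisfies (i)--(iii) and has at most $\binom{M-1+n}{n}+2$ components. In Case 1 this number is $m+2\leq k$. In Case 2 it is at most $(e(\kappa+1))^n+2\leq\kappa^{2n}\leq k$.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:sq}}
Let $a=A/\gamma-1$. For a $d\times n$ matrix $U$ with orthonormal columns, let $F_U(x)=(1+a(U^\top x))\gamma(x)$. This is a $k$-GMM whose covariances have eigenvalues $1/\kappa$ and $1$. For $C_1$ large, we have $n\leq d^{1/8}$, $\|a\|_{L^2(\gamma)}^2\leq d^{M/8}/2$, and $\tau:=d^{-M/16}\leq\eps$.

For independent uniformly random $U$ and $V$, each entry of $U^\top V$ exceeds $d^{-3/8}$ in absolute value with probability at most $2\exp(-d^{1/4}/2)$. So there is a family $\mathcal U$ of $2^{\Omega(d^{1/4})}$ such matrices with $\|U^\top V\|\leq d^{-1/4}$ for all distinct $U,V\in\mathcal U$. For any $g\in L^2(\gamma)$, the correlation of $a(U^\top x)$ and $g(V^\top x)$ equals $\sum_j\langle a_j,(U^\top V)^{\otimes j}g_j\rangle$, where $a_j$ and $g_j$ are the tensors of Hermite coefficients of order $j$. By (i), $a_j=0$ for $j<M$. Hence, for $U\neq V$,
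\begin{equation}\label{eq:corr}
|\E_\gamma[a(U^\top x)\,g(V^\top x)]|\leq d^{-M/4}\,\|a\|_{L^2(\gamma)}\|g\|_{L^2(\gamma)} .
\end{equation}
Taking $g=T$ and using (iii), the means of $T(V^\top x)$ under $F_V$ and $F_U$ differ by at least $9\eps$. So $\dtv(F_U,F_V)>2\eps$, and no hypothesis is $\eps$-close to two members of the family.

Fix a query $q$, and suppose that $|\E_{F_U}[q]-\E_\gamma[q]|>\tau$ for $s$ matrices $U\in\mathcal U$. Add the corresponding functions $a(U^\top x)$ with suitable signs. By Cauchy--Schwarz and~\eqref{eq:corr} with $g=a$,
\[
s^2\tau^2\leq(s+s^2d^{-M/4})\,\|a\|_{L^2(\gamma)}^2\leq sd^{M/8}/2+s^2\tau^2/2 .
\]
Thus $s\leq d^{M/4}$. Let the oracle answer $\E_\gamma[q]$ whenever this is allowed, and fix the random choices of an algorithm that makes $N$ queries. For all but $Nd^{M/4}$ of the $U\in\mathcal U$, the algorithm receives the same answers and returns the same hypothesis. So it succeeds on a uniformly random $U$ with probability at most $(Nd^{M/4}+1)/|\mathcal U|$. Since $d\geq(m^*)^{C_1}$, we have $d^{M/4}\leq|\mathcal U|^{1/2}$, and the theorem follows. \qed

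\section{Conclusions}\label{sec:concl}

We have shown that the exponential cost of learning Gaussian mixtures in high dimensions is due to ill-conditioned components. With condition number $\kappa$, we gave an algorithm and an SQ lower bound whose exponents are both of order $\kappa(\log k/\log\kappa+\log(1/\eps))$. When the covariances are comparable and no weight is tiny, good coordinates can themselves be learned, and the running time remains quasi-polynomial.

Several questions remain. Can the hypothesis in Theorem~\ref{thm:cond} be taken to be a mixture of $\poly(k/\eps)$ Gaussians? Can the exponent in Theorem~\ref{thm:aff} be reduced to $O(\log(1/(w\eps)))$ for a common covariance? Finally, the parallel pancakes rely on distinct means. Can mixtures of {\em centered} Gaussians with arbitrary covariances be learned in quasi-polynomial time?

\end{document}
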